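\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\T}{\mc{T}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tors}{{\rm tors}}

\begin{document}

\title{Torsion growth in covers of right-angled hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a closed hyperbolic 3-manifold $M$ such that every number in $[0,1/6\pi]$ is the limit of $\log|H_1(M_k;\mb{Z})_\tors|/\vol(M_k)$ for a sequence of finite covers $M_k$ of $M$ which converges to $\mb{H}^3$ in the sense of Benjamini and Schramm. The value $1/6\pi$ proves a conjecture of L\^e for $M$.
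\end{abstract}

\maketitle

\section{Introduction}

By the approximation theorem of L\"uck \cite{Lu94}, the first Betti number grows sublinearly in the volume along every tower of normal covers of a closed hyperbolic 3-manifold $M$ whose groups intersect trivially. The same holds for every sequence of finite covers $M_k$ which {\em converges to $\mb{H}^3$ in the sense of Benjamini and Schramm} \cite{ABB17}. This means that for every $R>0$, the points of injectivity radius less than $R$ make up a proportion of the volume of $M_k$ which tends to zero.

The torsion in the first homology is much less understood. For a closed hyperbolic 3-manifold $N$ put
\[
\tau(N):=\frac{\log|H_1(N;\mb{Z})_\tors|}{\vol(N)}.
\]
The $L^2$-torsion of $M$ equals $-\vol(M)/6\pi$ \cite{LS99}, which suggests that $\tau(M_k)$ should tend to $1/6\pi$. This was conjectured by Bergeron and Venkatesh \cite{BV13} for congruence towers of arithmetic manifolds, and by L\"uck \cite{Lu13} for towers of normal covers. L\^e \cite{Le18} proved that
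\begin{equation}\label{le}
\limsup_{k\to\infty}\tau(M_k)\le\frac{1}{6\pi}
\end{equation}
for every Benjamini--Schramm convergent sequence of finite covers of $M$ (in his terminology, for every trace convergent sequence). He conjectured that for every $M$ this bound is attained by some such sequence.

Lower bounds are known in other situations. Bergeron and Venkatesh \cite{BV13} obtain exponential growth for strongly acyclic coefficient systems, a condition which excludes the trivial one. In abelian covers the growth is governed by Mahler measures \cite{SW02}, \cite{Le14}, but such covers do not converge to $\mb{H}^3$. Sun \cite{Su15} showed that every finite abelian group is a direct summand of the first homology of some finite cover of $M$. Closest to our result is work of Liu \cite{Li19}, who constructed nested finite index subgroups of $\pi_1(M)$ with trivial intersection and exponential torsion growth. These subgroups are not normal in general, and for such chains a trivial intersection only forces the injectivity radius to be large at a basepoint.

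In the opposite direction, Brock and Dunfield \cite{BD15} found integer homology spheres which converge to $\mb{H}^3$ in the sense of Benjamini and Schramm. They are not constructed as covers of a fixed manifold. To our knowledge, the limit of $\tau(M_k)$ has not been determined for any Benjamini--Schramm convergent sequence of covers of a closed hyperbolic 3-manifold, and it was not known whether it can be positive.

We find all possible limits for the following classical family of manifolds, which goes back to L\"obell (see \cite{Ve87}). Let $P\subset\mb{H}^3$ be a compact right-angled polyhedron, for instance the regular right-angled dodecahedron, and let $W$ be the group generated by the reflections in its faces. By the four colour theorem, we can label the faces by the vectors
\[
e_1,\quad e_2,\quad e_3,\quad e_1+e_2+e_3\quad\text{ in }G_0:=\mb{F}_2^3
\]
so that adjacent faces have distinct labels. This defines a homomorphism $\kappa:W\to G_0$. Any three of the four vectors are linearly independent, so the kernel $\Gamma$ of $\kappa$ is torsion free. The quotient $M_P:=\mb{H}^3/\Gamma$ is a closed orientable hyperbolic 3-manifold made of eight copies of $P$.

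\begin{theo}\label{main}
For every $\theta\in[0,1/6\pi]$ there is a sequence of finite covers $M_k$ of $M_P$ which converges to $\mb{H}^3$ in the sense of Benjamini and Schramm and satisfies
\[
\lim_{k\to\infty}\frac{\log|H_1(M_k;\mb{Z})_\tors|}{\vol(M_k)}=\theta.
\]
\end{theo}

By (\ref{le}), no other limit can occur. The case $\theta=1/6\pi$ is L\^e's conjecture for $M_P$. The remaining cases show that, unlike the growth of Betti numbers, torsion growth depends on the sequence of covers. Exponential growth persists in the whole commensurability class:

\begin{coro}\label{commensurable}
Every closed hyperbolic 3-manifold which is commensurable with a right-angled reflection group has a Benjamini--Schramm convergent sequence of finite covers $M_k'$ with $\liminf_k\tau(M_k')>0$.
\end{coro}

We do not claim that our covers are normal or nested, and their injectivity radius is only shown to be large on most of the volume. Thus the conjectures on normal towers and on congruence towers are not addressed here, nor is L\^e's conjecture for a general $M$.

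\subsection*{Strategy of the proof}
The design of the covers has a parallel in the work of Hamenst\"adt and Viaggi \cite{HV22} on random Heegaard splittings. They assemble a closed manifold from pieces of convex cocompact manifolds in such a way that a long product region carries almost all of the volume. The gluing is confined to a negligible set, and a global invariant, in their case the bottom of the spectrum, can be read off from the pieces. We use a similar decomposition for torsion. Since our manifolds have to cover $M_P$, the gluing must be exact, and where they interpolate metrics we use reflections, as in the work of Scott \cite{Sc78}.

Our building block is a convex cocompact handlebody $Y$ whose convex core fills a large part of the product region of a virtual fibre. Its boundary is negligible compared to its volume. If $Y$ has right-angled corners, then a colouring of its faces by elements of a group $G\simeq\mb{F}_2^{k+3}$ tells us how to glue $|G|$ copies of $Y$ to a cover of $M_P$. Up to a small error, the first homology of this cover is the sum of the groups $H_1(Y,D_\chi)$, where $\chi$ runs through the characters of $G$ and $D_\chi\subset\partial Y$ is a union of faces.

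Two things remain to be shown. First, after passing to a finite cover of $Y$ there is a graph $\Theta\subset\partial Y$ such that $H_1(Y,\Theta)$ is finite, of order at least roughly $e^{\vol(Y)/6\pi}$. The usual obstacle to such a bound is the presence of very small eigenvalues. It does not arise here, since the fundamental group is free and we are allowed to select $\Theta$ afterwards, with the Cauchy--Binet formula. Second, the colouring can be chosen so that $D_\chi$ carries the same homology as $\Theta$ for almost all $\chi$ at once. This is our main technical result (Proposition \ref{gluing}).

\subsection*{Organization of the article}
In Section \ref{handlebodies} we find handlebodies with small boundary. Section \ref{cutandglue} explains how to cut them along reflection planes and how to glue the copies, and it describes the homology of the result. The graph $\Theta$ is constructed in Section \ref{graphs} and the colouring in Section \ref{colouring}. Theorem \ref{main} and Corollary \ref{commensurable} are deduced in Section \ref{growth}. Appendix \ref{l2} contains an inequality for Fuglede--Kadison determinants.

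\section{Convex cocompact handlebodies with small boundary}\label{handlebodies}

The goal of this section is to find the building blocks for our covers.

\begin{center}
\begin{minipage}{.85\linewidth}
{\bf Standing assumptions}. We fix $P$ and $\kappa$ and write $M=M_P=\mb{H}^3/\Gamma$. The letter $c$ denotes positive constants which only depend on these data and may change from line to line. A subscript, as in $c_R$, indicates a further dependence. Homology has integer coefficients.
\end{minipage}
\end{center}

\subsection{Handlebody groups}

\begin{dfn}[Handlebody Group]
A {\em handlebody group} is a convex cocompact free subgroup $F<\Gamma$ whose convex core has non-empty interior.
\end{dfn}

For such a group we write $\Omega$ for the domain of discontinuity, $\mc{C}\subset\mb{H}^3$ for the convex hull of the limit set and $C=\mc{C}/F$ for the convex core. Both $C$ and $\hat H:=(\mb{H}^3\cup\Omega)/F$ are handlebodies whose genus is the rank of $F$. We denote by $X=\Omega/F$ the boundary of $\hat H$.

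Let $v(F)$ be the volume of $C$, and let $b(F)\geq 1$ be the least number of balls of radius one in $\mb{H}^3/F$ which cover $\partial C$. Then
\begin{equation}\label{shell}
\vol\{x\in\mb{H}^3/F\mid d(x,\partial C)\le R\}\le c_R\,b(F).
\end{equation}
A subgroup $F'<F$ of index $n$ has the same convex hull, and it satisfies $v(F')=nv(F)$ and $b(F')\le nb(F)$.

The following is the main result of the section. Free subgroups whose quotients have small Cheeger constant appear in \cite{Bo09} and \cite{LLR08}. We give a direct proof of the version we need.

\begin{pro}\label{small}
For every $\ep>0$ there is a handlebody group $F$ with $b(F)\le\ep\, v(F)$.
\end{pro}

\subsection{Subgroups of a fibre}
By a theorem of Agol \cite{Ag08}, a finite cover of $M$ fibres over the circle. Fix a fibre $\Sigma$, of genus $h$, and view $\pi_1(\Sigma)$ as a subgroup of $\Gamma$. The manifold $Q=\mb{H}^3/\pi_1(\Sigma)\simeq\Sigma\times\mb{R}$ has infinite volume.

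Choose two simple closed curves $\gamma$ and $u$ on $\Sigma$ which cross once. The infinite cyclic cover of $\Sigma$ dual to $\gamma$ is a chain of copies $\Sigma^l$, $l\in\mb{Z}$, of the surface $\Sigma$ cut along $\gamma$. Let $F_\infty<\pi_1(\Sigma)$ be its fundamental group. The preimage of $u$ is a line running through the chain, and we use it to connect basepoints. This defines subgroups
\[
F_{i,j}=\pi_1(\Sigma^i\cup\dots\cup\Sigma^j)<F_\infty\quad\text{ with }\quad uF_{i,j}u^{-1}=F_{i+1,j+1}.
\]
The group $F_j:=F_{1,j}$ is free of rank $1+j(2h-2)$. Being finitely generated and of infinite index in the fibre group, it is convex cocompact \cite{SS90}. Proposition \ref{small} follows from the next two lemmas.

\begin{lem}
We have $v(F_j)/j\to\infty$.
\end{lem}

\begin{proof}
Given $V>0$, choose a compact set $B\subset\mb{H}^3$ of volume $V$ which projects injectively to $Q$. A non-trivial normal subgroup has the same limit set as the ambient group, so the limit set of $\pi_1(\Sigma)$, and then that of $F_\infty$, is the whole sphere. Hence the fixed points of elements of $F_\infty$ are dense, and $B$ lies in the convex hull of the limit set of $F_{-i,i}$ for some $i$.

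For $i<l\le j-i$ the group $F_j$ contains $u^lF_{-i,i}u^{-l}$, so its convex hull contains $u^lB$. The union of the sets $u^lB$ projects injectively to $\mb{H}^3/F_\infty$, and therefore to $\mb{H}^3/F_j$. This gives $v(F_j)\ge(j-2i)V$.
\end{proof}

\begin{lem}
For large $j$ we have $b(F_j)\le cj$.
\end{lem}

\begin{proof}
Fix a smooth homotopy equivalence $\Sigma\to Q$. Lift it to $\Sigma^1\cup\dots\cup\Sigma^j$ and compose with the nearest point retraction of $\mb{H}^3/F_j$ onto its convex core $C$. We obtain a $\pi_1$-surjective map to $C$ whose image $Z$ is connected and can be covered by $cj$ balls of radius one.

Fix $\ep\in(0,1/2)$ so that $2\ep$ is smaller than the injectivity radius of $M$. In its path metric, $\partial C$ is a hyperbolic surface \cite{EM87}, and its area is at most $cj$. Thus its points of intrinsic injectivity radius at least $\ep$ can be covered by $cj$ balls of radius one.

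Any other point $x\in\partial C$ lies on an essential simple loop in $\partial C$ of length less than $2\ep$. This loop lies on the boundary of the convex body $C\cap \overline{B}(x,2\ep)$. Coning it off from an interior point of this body yields an essential disk in the handlebody $C$. The fundamental group of a component of the complement of this disk is a proper free factor of $F_j$, so the disk meets $Z$. Hence $d(x,Z)\le2\ep$, and the lemma follows.
\end{proof}

\section{Cut and glue construction}\label{cutandglue}

We now cut $\mb{H}^3/F$ along reflection planes and assemble copies of the resulting compact piece to a cover of $M$. This procedure is due to Scott \cite{Sc78}, see also \cite{ALR01}. For the gluing and its homology we follow the formalism of \cite{Da08}.

\subsection{Walls}
The $W$-translates of $P$ are the {\em chambers} of a tiling of $\mb{H}^3$. A {\em cell} is a cell of this tiling, and a {\em wall} is the fixed plane of a reflection in $W$. The {\em colour} $\kappa(\Pi)$ of a wall $\Pi$ is the image of its reflection under $\kappa$. It is invariant under $W$. Two distinct walls which meet are orthogonal and have distinct colours.

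Let $F$ be a handlebody group and let $\mc{C}_t$ be the closed $t$-neighbourhood of $\mc{C}$. The surface $\partial\mc{C}_1$ is of class $C^{1,1}$, with principal curvatures between $\tanh 1$ and $\coth 1$ almost everywhere. Its outward normal rays foliate $\mb{H}^3-\mc{C}_1$, and their endpoints define a homeomorphism $\partial\mc{C}_1\to\Omega$ (see \cite{EM87}). For $\xi\in\Omega$ and $t\geq 1$, let $r_\xi(t)$ be the point at distance $t$ from $\mc{C}$ on the normal ray which ends at $\xi$.

We equip $\Omega$ and $X$ with the path metric of $\partial\mc{C}_1$. By the curvature bounds, on a ball of definite radius about $\xi$ this metric is uniformly bilipschitz to the visual metric seen from $r_\xi(1)$.

If a wall $\Pi$ is disjoint from $\mc{C}_1$, we denote by $H_\Pi$ the open half-space bounded by $\Pi$ which misses $\mc{C}$, and by $B_\Pi\subset\Omega$ its open disk at infinity.

\begin{lem}\label{walls}
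There is $c>0$ such that the following holds for every handlebody group and every $\xi\in\Omega$.
\begin{enumerate}
\item For $t\ge2$ there is a wall $\Pi$ disjoint from $\mc{C}_t$ with $r_\xi(t+c)\in H_\Pi$.
\item If $t\ge c$ and $\Pi$ is disjoint from $\mc{C}_t$, then ${\rm diam}(B_\Pi)\le ce^{-t}$.
\item If $t\ge c$ and $a$ is the colour of a face of $P$, then there is a wall $\Pi$ of colour $a$, disjoint from $\mc{C}_t$, such that $B_\Pi$ is contained in $B(\xi,ce^{-t})$ and contains a ball of radius $e^{-t}/c$.
\end{enumerate}
\end{lem}

\begin{proof}
For a unit tangent vector $w$ of $\mb{H}^3$, let $H_w$ be the open half-space orthogonal to $w$ into which $w$ points. Call a wall {\em ahead of $w$} if it lies in $H_w$ and its circle at infinity lies in the open disk at infinity of $H_w$.

Since chambers are compact, the ray defined by $w$ crosses infinitely many walls transversely. By local finiteness these walls shrink to the endpoint of the ray, so one of them is ahead of $w$. There is also a wall of colour $a$ ahead of $w$. To see this, apply to any wall of colour $a$ a high power of a loxodromic element of $W$ whose attracting fixed point lies in the disk of $H_w$ and whose repelling fixed point is not on the circle of the wall. Both conditions are open in $w$, and $W$ is cocompact. Hence the crossing point in the first case, and the wall in the second, can be found within distance $c$ of the footpoint of $w$.

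Take $w=r_\xi'(t)$. By convexity, $H_w$ is disjoint from $\mc{C}_t$. This proves (1). The second wall bounds a disk which, seen from $r_\xi(1)$, has radius comparable to $e^{-t}$ and lies within $ce^{-t}$ of $\xi$. This proves (3). In (2), the half-space $H_\Pi$ has distance at least $t-1$ from $r_\zeta(1)$ for any $\zeta\in B_\Pi$, so its visual diameter from that point is at most $ce^{-t}$.
\end{proof}

\subsection{Gluing blocks}

\begin{dfn}[Gluing Block]
Let $t\ge2$, and let $\mc{W}$ be an $F$-invariant family of walls disjoint from $\mc{C}_1$ which contains all walls disjoint from $\mc{C}_t$. Put
\[
\tilde Y=\mb{H}^3-\bigcup_{\Pi\in\mc{W}}H_\Pi.
\]
We call $Y=\tilde Y/F$ a {\em gluing block of depth $t$}. A {\em face} of $Y$ is the image of a two-dimensional set $\tilde Y\cap\Pi$ with $\Pi\in\mc{W}$. It inherits the colour of $\Pi$.
\end{dfn}

The set $\tilde Y$ is a convex union of chambers, and all its dihedral angles are right angles. It contains $\mc{C}_1$ in its interior, and by Lemma \ref{walls}(1) it lies in $\mc{C}_{t+c}$. Let $e(Y)$ be the number of cells in $\partial Y$. By (\ref{shell}),
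\begin{equation}\label{block}
v(F)\le\vol(Y)\le v(F)+c_t\,b(F)\quad\text{ and }\quad e(Y)\le c_t\,b(F).
\end{equation}

Every normal ray meets $\partial\tilde Y$ exactly once. We use the rays to identify $(Y,\partial Y)$ with $(\hat H,X)$. A ray which crosses $\Pi$ ends in $B_\Pi$, so under this identification {\em a face lying on the wall $\Pi$ is contained in the image of $B_\Pi$ in $X$.}

Let $Y_0$ be the block defined by the walls which are disjoint from $\mc{C}_2$. The barycentric subdivision of the cells of $\partial Y_0$ gives a triangulation $\T$ of $X$ with at most $c\,b(F)$ simplices and with valences at most $c$. The triangulation belonging to a finite index subgroup of $F$ is the lift of $\T$.

A normal ray crosses $\partial\tilde Y_0$ within bounded distance of its initial point, and $\tilde Y_0$ contains the unit ball about this point. Thus the crossing angle is bounded from below, and the identification of $\partial Y_0$ with $X$ is $c$-bilipschitz. As the triangles of $\partial Y_0$ have finitely many shapes, {\em the metric on $X$ is $c$-bilipschitz to the metric in which every triangle of $\T$ is equilateral with unit sides.}

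\subsection{Reflections}
Let $G=G_0\times\mb{F}_2^k$ with $k\ge0$. A {\em colouring} of a block $Y$ is a function $\lambda=(\kappa,\mu)$ from the faces of $Y$ to $G$, whose first component is the colour defined above and whose second component is arbitrary. For $y\in Y$ let $G_y<G$ be generated by the values of $\lambda$ on the faces which contain $y$. Define
\[
N(Y,\lambda)=(Y\times G)/\sim,\quad\text{ where }(y,g)\sim(y,g')\text{ if }g-g'\in G_y.
\]

The faces through a point have linearly independent colours. Hence the copies of $Y$ fit together around every point like the orthants in $\mb{R}^3$, and $N(Y,\lambda)$ is a closed hyperbolic manifold of volume $|G|\vol(Y)$. It may be disconnected, but $G$ acts on it by isometries and is transitive on the components.

Let $p:Y\to M$ be the projection. The group $G_0=W/\Gamma$ acts on $M$, and the colour of a face fixes the image of that face pointwise. Therefore
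\[
(y,g_0,g_1)\mapsto g_0\cdot p(y)
\]
is a well defined local isometry. It follows that {\em every component of $N(Y,\lambda)$ is a finite cover of $M$.}

For a character $\chi:G\to\mb{F}_2$, let $D_\chi\subset\partial Y$ be the union of the faces $f$ with $\chi(\lambda(f))=1$, and let $T_\chi$ be the order of $H_1(Y,D_\chi)_\tors$. We denote by $\omega$ the sum of the three coordinates of $G_0$, viewed as a character of $G_0$ or of $G$. It takes the value one on every colour.

\begin{lem}\label{homology}
Let $N=N(Y,\lambda)$.
\begin{enumerate}
\item $T_\chi$ is the order of the torsion subgroup of the cokernel of $H_1(D_\chi)\to H_1(Y)$.
\item $T_{\chi+\omega}=T_\chi$ and $\log T_\chi\le c\,\vol(Y)$.
\item $H_1(N)$ is generated by $|G|\,e(Y)$ elements, and
\[
\Big|\log|H_1(N)_\tors|-\sum_\chi\log T_\chi\Big|\le|G|\,e(Y)\log|G|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The cokernel in (1) is a subgroup of $H_1(Y,D_\chi)$, and the quotient embeds in the free abelian group $H_0(D_\chi)$. This proves (1).

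The subsurfaces $D_\chi$ and $D_{\chi+\omega}$ are complementary in $\partial Y$. By duality we have $H_1(Y,D_{\chi+\omega})\simeq H^2(Y,D_\chi)$, and the torsion of the latter group is isomorphic to that of $H_1(Y,D_\chi)$. Moreover, $T_\chi$ divides every non-zero minor of maximal size of the boundary operator $C_2(Y,D_\chi)\to C_1(Y,D_\chi)$. This operator has at most $c\,\vol(Y)$ columns, each of norm at most $c$, so Hadamard's inequality completes the proof of (2).

Since $\pi_1(\partial Y)$ surjects onto $\pi_1(Y)$, the group $H_1(Y)$ is generated by $e(Y)$ elements. For the same reason, $H_1(N)$ is generated by cycles in the union of the copies of $\partial Y$, and hence by $|G|\,e(Y)$ elements.

For a cell $\sigma$ of $Y$, write $G_\sigma$ for the group $G_y$ at its interior points. Then $\sigma\subset D_\chi$ if and only if $\chi$ does not vanish on $G_\sigma$. Thus the formulas
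\[
i_\chi(\sigma)=\sum_{g\in G}(-1)^{\chi(g)}(\sigma,g),\qquad p_\chi(\sigma,g)=(-1)^{\chi(g)}\sigma
\]
define chain maps $i_\chi:C_*(Y,D_\chi)\to C_*(N)$ and $p_\chi:C_*(N)\to C_*(Y,D_\chi)$. By orthogonality of characters, $p_{\chi'}i_\chi=0$ for $\chi'\ne\chi$, and both $p_\chi i_\chi$ and $\sum_\chi i_\chi p_\chi$ are multiplication by $|G|$. We obtain homomorphisms in both directions between $H_1(N)_\tors$ and $\bigoplus_\chi H_1(Y,D_\chi)_\tors$ whose kernels are annihilated by $|G|$. Each kernel is generated by $|G|\,e(Y)$ elements, so its order is at most $|G|^{|G|e(Y)}$.
\end{proof}

\section{Graphs of large index}\label{graphs}

In this section we locate the source of the torsion. A {\em spanning graph} of $\T$ is a subgraph $\Theta$ of its 1-skeleton which contains all vertices. Its {\em index} is the order of the cokernel of $H_1(\Theta)\to H_1(\hat H)$.

\begin{pro}\label{index}
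Let $F$ be a handlebody group and let $R>0$. There are a subgroup $F'<F$ of finite index $n$ and a spanning graph $\Theta$ in the boundary of its handlebody such that $\mb{H}^3/F'$ has injectivity radius greater than $R$, and the index $T$ of $\Theta$ satisfies
\[
\frac{v(F)}{6\pi}-c\,b(F)\le\frac{\log T}{n}\le c\,(v(F)+b(F)).
\]
\end{pro}

We first prove an $L^2$-version of the lower bound, and we then transfer it to finite covers.

\subsection{A spine}
Choose a triangle $\sigma_0$ of $\T$ and a complete system of disjoint meridian disks for $\hat H$ which avoid $\sigma_0$. The handlebody $\hat H$ is obtained from $X$ by attaching these disks and one 3-cell. It collapses through $\sigma_0$ onto the union of the disks with $X-{\rm int}(\sigma_0)$.

Homotope the attaching maps of the disks within $X-{\rm int}(\sigma_0)$ into the 1-skeleton of $\T$. This yields a CW-complex $K^+\supset X$ which is homotopy equivalent to $\hat H$ relative to $X$. Let $K\subset K^+$ be obtained by removing $\sigma_0$ and the 3-cell. Then $K$ is a 2-complex with the same 1-skeleton as $\T$, and its inclusion is a homotopy equivalence. Let
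\[
A:C_2(\tilde K)\to C_1(\tilde K)
\]
be the boundary operator of its universal cover, viewed as a matrix over $\mb{Z}F$. We have no control on the size of the entries of $A$.

\begin{lem}\label{split}
The matrix $A$ has a left inverse over $\mb{Z}F$.
\end{lem}

\begin{proof}
Since $\tilde K$ is contractible, $A$ is injective and its cokernel is the module of boundaries in $C_0(\tilde K)$. This module is projective, because $F$ has cohomological dimension one.
\end{proof}

We write $\det_F$ for the Fuglede--Kadison determinant over $F$ (see Appendix \ref{l2}).

\begin{lem}\label{fk}
We have $\log\det_F(A)\ge v(F)/6\pi-c\,b(F)$.
\end{lem}

\begin{proof}
Let $N$ be a component of $N(Y_0,\kappa)$, and suppose that it consists of $d$ copies of $Y_0$. The fundamental group of each copy injects into $\Delta=\pi_1(N)$, as it injects into $\Gamma$ under the covering $N\to M$.

The union $Z\subset N$ of the boundaries of the copies is triangulated by the copies of $\T$. Up to homeomorphism, $N$ is obtained by attaching to $Z$ a cylinder $X\times[0,1]$ for each copy of $Y_0$, and gluing $\hat H$ to the free end of each cylinder. Give the cylinders the product cell structure and replace each $\hat H$ by $K^+$. We get a finite CW-complex $L$ which is homotopy equivalent to $N$ and contains $d$ disjoint copies of $K$.

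The 2-cells of $L$ outside these copies are triangles and squares, and there are at most $c\,d\,b(F)$ of them. On the 2-cells of the copies of $K$, the boundary operator $A'$ of $\tilde L$ is a direct sum of $d$ matrices induced from $A$ by injections $F\to\Delta$. Hence $A'$ has a left inverse, and $\det_\Delta(A')=\det_F(A)^d$. Proposition \ref{l2bound} gives
\[
d\log{\det}_F(A)\ge\frac{\vol(N)}{6\pi}-c\,d\,b(F).
\]
As $\vol(N)=d\,\vol(Y_0)\ge d\,v(F)$, the lemma follows.
\end{proof}

\subsection{The proof of Proposition \ref{index}}
Let $F^{(i)}$ be a decreasing sequence of normal subgroups of $F$, of finite index $n_i$ and with trivial intersection. Since $F$ is convex cocompact, the injectivity radius of $\mb{H}^3/F^{(i)}$ tends to infinity. Let $K_i\to K$ be the corresponding cover, and let $A_i:C_2(K_i)\to C_1(K_i)$ be its boundary operator. It is the image of $A$ under the regular representation of $F/F^{(i)}$.

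By Lemma \ref{split}, the spectra of all the operators $A_i^TA_i$, and of $A^*A$ acting on $\ell^2$-chains, lie in one compact subinterval of $(0,\infty)$. For a polynomial $q$, the number ${\rm tr}\,q(A_i^TA_i)/n_i$ equals the von Neumann trace of $q(A^*A)$ once $i$ is large. Approximating the logarithm uniformly by polynomials on the interval, we find
\begin{equation}\label{limit}
\frac{1}{2n_i}\log\det(A_i^TA_i)\to\log{\det}_F(A).
\end{equation}

The rows of $A_i$ are indexed by the edges of $K_i$, and there are at most $c\,n_i\,b(F)$ of them. By the Cauchy--Binet formula, $\det(A_i^TA_i)$ is the sum of the squares of the maximal minors of $A_i$. The number of these minors is at most $2^{c\,n_ib(F)}$. By (\ref{limit}) and Lemma \ref{fk}, for large $i$ there is therefore a set $S$ of edges for which the square submatrix $A_{i,S}$ satisfies
\[
\log|\det A_{i,S}|\ge n_i\Big(\frac{v(F)}{6\pi}-c\,b(F)\Big),
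\]
and in particular is non-singular.

Put $F'=F^{(i)}$, and let $\Theta$ be the spanning graph formed by the edges which do not belong to $S$. The chain complex of the pair $(K_i,\Theta)$ consists of the single map $A_{i,S}$. Thus $H_1(K_i,\Theta)$ is finite, of order $|\det A_{i,S}|$. As in Lemma \ref{homology}(1), this order is the index $T$ of $\Theta$. This proves the lower bound.

For the upper bound, notice that $\Theta$ is a subcomplex of the barycentric subdivision of an $n_i$-sheeted cover of $Y_0$. Hadamard's inequality gives $\log T\le c\,n_i\vol(Y_0)$, and we conclude with (\ref{block}). \qed

\section{Gluing}\label{colouring}

We now show that the homology carried by the surfaces $D_\chi$ can be prescribed for almost all characters simultaneously.

Let $k\ge1$ and $G=G_0\times\mb{F}_2^k$. A character of $G$ is a pair $(\alpha,\beta)$ of characters of the two factors. Fix a group $\mc{A}$ of four characters of $G_0$ which does not contain $\omega$, and put
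\[
\mc{S}_k=\{(\alpha,\beta)\mid\alpha\in\mc{A},\ \beta\ne0\}.
\]
This set has $2^{k+2}-4$ elements. Apart from the eight characters with $\beta=0$, every character of $G$ can be written uniquely as $s$ or $s+\omega$ with $s\in\mc{S}_k$.

\begin{pro}\label{gluing}
For every $k\ge1$ there is $t(k)\ge2$ with the following property. Let $F$ be a handlebody group, and for each $s\in\mc{S}_k$ let $\Theta_s$ be a spanning graph of $\T$. Then there are a gluing block $Y$ of depth $t(k)$ and a colouring $\lambda$ with values in $G$ such that for every $s\in\mc{S}_k$, the groups $H_1(D_s)$ and $H_1(\Theta_s)$ have the same image in $H_1(X)$.
\end{pro}

It is essential that $t(k)$ does not depend on $F$. The idea is to draw all the graphs and their duals on $X$ in general position, and to make the faces of $Y$ so small that each of them meets at most two of the graphs. A face then has to satisfy at most two linear equations.

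\subsection{Drawing the graphs}
The triangulation $\T$ determines a handle decomposition of $X$, with a disk for each vertex, a square for each edge and a disk for each triangle.

In the square of an edge, draw $|\mc{S}_k|$ parallel segments in the direction of the edge and $|\mc{S}_k|$ parallel segments across it. Label each of the two families by $\mc{S}_k$. In the disk of a vertex, join the ends of the segments labelled $s$ to a common point by an embedded piecewise linear star. Do the same in the disk of a triangle. We choose the stars for the different labels in general position. Since the valences of $\T$ are bounded, only finitely many configurations of labelled endpoints occur, and we fix one drawing for each of them.

Now, in the square of each edge, keep just one of the two segments labelled $s$. We keep the one in the direction of the edge if the edge belongs to $\Theta_s$, and the other one if it does not. Erase the arms of the stars which end at discarded segments. What remains of the label $s$ is a pair of disjoint graphs $E_s^1$ and $E_s^0$, where $E_s^1$ contains the centres of the stars in the vertex disks and $E_s^0$ those in the triangle disks. The graph $E_s^1$ is isotopic to $\Theta_s$, and $E^0_s$ is its dual. In particular,
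\begin{equation}\label{retract}
E_s^1\text{ is a deformation retract of }X-E_s^0.
\end{equation}
Graphs with distinct labels meet only in transverse double points, which we call {\em crossings}. For given $k$, the whole picture is assembled from finitely many local drawings.

\subsection{Walls at the crossings}
A crossing of two graphs whose labels have the same second component needs some care. We will cover it by a single face of a suitable colour. For this we use the following observation.

\begin{lem}\label{bothvalues}
A non-zero character in $\mc{A}$ takes both values on the colours of the faces of $P$.
\end{lem}

\begin{proof}
The three colours at a vertex of $P$ form a basis of $G_0$. A character which is constant on this basis equals $0$ or $\omega$.
\end{proof}

\begin{lem}\label{crossings}
There are $t_1,\delta>0$, only depending on $k$, with the following property. After an isotopy of the drawing, we can assign to each crossing $x$ an $F$-orbit of walls $\Pi_x$ disjoint from $\mc{C}_{t_1}$, whose disks project homeomorphically onto a disk $B_x\subset X$, so that:
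\begin{enumerate}
\item If $x\in E_s^i\cap E_{s'}^{i'}$, then $B_x$ meets none of the other graphs. If moreover $s=(\alpha,\beta)$ and $s'=(\alpha',\beta)$, then
\[
(\alpha+\alpha')(\kappa(\Pi_x))=i+i'\quad\text{ in }\mb{F}_2.
\]
\item A subset of $X$ of diameter less than $\delta$ which meets two of the graphs $E_s^i$ is contained in one of the disks $B_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $X$ is $c$-bilipschitz to the equilateral surface defined by $\T$. In each of the finitely many local drawings, choose pairwise disjoint disks $U_x$ about the crossings, in which the drawing consists of two arcs crossing once. There is $\eta=\eta(k)>0$ such that $U_x$ always contains $B(x,\eta)$.

Choose $t_1\geq 2$ so large that Lemma \ref{walls}(3) applies and $ce^{-t_1}<\eta/2$, and put $\eta'=e^{-t_1}/c$. For any prescribed colour of $P$, that lemma provides a wall $\Pi_x$ whose disk projects into $B(x,\eta/2)$ and contains a ball of radius $\eta'$. By Lemma \ref{bothvalues} we can prescribe the colour as required in (1).

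Next we move the crossing into $B_x$. In each local drawing, choose in advance a finite subset of the interior of $U_x$ which is $\eta'/2$-dense for every metric that is $c$-bilipschitz to the equilateral one. For each of its points $x'$, choose a piecewise linear homeomorphism of $U_x$ which fixes the boundary and sends $x$ to $x'$. One of these points satisfies $B(x',\eta'/2)\subset B_x$. Apply the corresponding homeomorphism to the two arcs. Property (1) is preserved since $B_x\subset U_x$.

The new picture is still assembled from finitely many local drawings, and its graphs are pairwise disjoint except at the points $x'$. By compactness there is $\delta=\delta(k)>0$ such that a set of diameter less than $\delta$ which meets two of them lies within distance $\eta'/2$ of some $x'$. This is (2).
\end{proof}

\subsection{The proof of Proposition \ref{gluing}}
By Lemma \ref{walls}(2) there is $t=t(k)\geq t_1$ such that the disk of every wall disjoint from $\mc{C}_t$ has diameter less than $\delta$. Let $\mc{W}$ consist of these walls together with the orbits of the walls $\Pi_x$. Let $Y$ be the resulting block of depth $t$.

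Consider a face $f$ of $Y$ on a wall $\Pi$, and recall that $f$ is contained in the image of $B_\Pi$. Suppose first that $\Pi$ is not in the orbit of any $\Pi_x$. Then $B_\Pi$ does not project into any $B_x$. Otherwise $H_\Pi$ would be properly contained in a translate of $H_{\Pi_x}$, and $\Pi$ would carry no face. By Lemma \ref{crossings}(2), the face $f$ meets at most one of the graphs. If instead $\Pi$ is in the orbit of $\Pi_x$, then $f$ meets at most the two graphs which cross at $x$.

We want to choose $\mu(f)\in\mb{F}_2^k$ so that
\begin{equation}\label{equation}
\alpha(\kappa(f))+\beta(\mu(f))=i\quad\text{ whenever $f$ meets }E^i_{(\alpha,\beta)}.
\end{equation}
This is a system of at most two linear equations for $\mu(f)$. A single equation has a solution because $\beta\ne0$. Two equations with $\beta\ne\beta'$ have a solution because distinct non-zero characters are linearly independent over $\mb{F}_2$. Two equations with $\beta=\beta'$ coincide, by Lemma \ref{crossings}(1). Hence $\mu$ exists, and we put $\lambda=(\kappa,\mu)$.

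By (\ref{equation}), every face which meets $E_s^1$ belongs to $D_s$, and no face which meets $E_s^0$ does. Therefore
\[
E_s^1\subset D_s\subset X-E_s^0.
\]
By (\ref{retract}), the first homology groups of these three sets have the same image in $H_1(X)$. Since $E^1_s$ is isotopic to $\Theta_s$, this proves the proposition. \qed

\section{Torsion growth}\label{growth}

We are now in a position to construct the covers.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\theta\in[0,1/6\pi]$ and $k\ge1$. We write $O(1/k)$ for a quantity of absolute value at most $c/k$.

Finitely many error terms of the form $c_k\,b(F)/v(F)$ appear below, with constants which depend on $k$ and on $t(k)$ but not on $F$. By Proposition \ref{small} we can choose a handlebody group $F$ for which all of them are at most $1/k$. Apply Proposition \ref{index} with $R=k$. We obtain a subgroup $F'$, of volume $V=v(F')$, and a spanning graph $\Theta$ of index $T$, with
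\begin{equation}\label{rate}
\frac{b(F')}{V}\le\frac{b(F)}{v(F)}\quad\text{ and }\quad\frac{1}{6\pi}-\frac1k\le\frac{\log T}{V}\le c.
\end{equation}

As $q$ runs through the integers from $0$ to $|\mc{S}_k|=2^{k+2}-4$, the number $q/2^{k+2}$ increases from $0$ to $1-2^{-k}$ in steps of size $2^{-k-2}$. By (\ref{rate}) we can therefore choose $q$ so that
\begin{equation}\label{choice}
\frac{q}{2^{k+2}}\cdot\frac{\log T}{V}=\theta+O(1/k).
\end{equation}
Put $\Theta_s=\Theta$ for $q$ of the elements $s\in\mc{S}_k$. For the others, let $\Theta_s$ be the entire 1-skeleton, which has index one. Let $Y$ and $\lambda$ be the block and the colouring which Proposition \ref{gluing} provides for $F'$ and these graphs, and put $N=N(Y,\lambda)$. Here $|G|=2^{k+3}$. By (\ref{block}) and the choice of $F$,
\begin{equation}\label{errors}
\frac{\vol(Y)}{V}=1+O(1/k)\quad\text{ and }\quad\frac{e(Y)\log|G|}{V}=O(1/k).
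\end{equation}

By Lemma \ref{homology}(1) and (2), we have $T_\chi=T$ for $2q$ of the characters with $\beta\neq0$, and $T_\chi=1$ for the remaining ones. The eight characters with $\beta=0$ satisfy $\log T_\chi\le c\,\vol(Y)$. Lemma \ref{homology}(3), together with (\ref{rate}), (\ref{choice}) and (\ref{errors}), now gives
\[
\frac{\log|H_1(N)_\tors|}{\vol(N)}=\frac{2q\log T}{2^{k+3}\vol(Y)}+O(1/k)=\theta+O(1/k).
\]
Let $M_k$ be a component of $N$. It is a finite cover of $M$. Since all components of $N$ are isometric, we have $\tau(M_k)=\theta+O(1/k)$.

It remains to check the convergence to $\mb{H}^3$. Let $C'\subset{\rm int}(Y)$ be the convex core of $\mb{H}^3/F'$. If $y\in C'$ has distance more than $k$ from $\partial C'$, then the ball of radius $k$ about $y$ is contained in $C'$ and is isometric to a ball in $\mb{H}^3$. The interior of each copy of $Y$ is embedded in $M_k$, so the injectivity radius of $M_k$ at each copy of $y$ is at least $k$. By (\ref{shell}) and (\ref{block}), the other points of $Y$ have volume at most $c_k\,b(F')$. They make up a proportion $O(1/k)$ of the volume, as required.
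\end{proof}

\begin{proof}[Proof of Corollary \ref{commensurable}]
The given manifold has a finite cover $M'$ which also covers some $M_P$, say with degree $d$. Let $M_k$ be the covers of $M_P$ constructed above for $\theta=1/6\pi$, and let $M_k'$ be a component of the fibre product of $M_k$ and $M'$. It covers $M_k$ with degree $d_k\le d$, so the sequence $M_k'$ converges to $\mb{H}^3$ as well.

By Lemma \ref{homology}(3) and (\ref{errors}), the group $H_1(M_k)$ is generated by $m_k=o(\vol(M_k))$ elements. The kernel of the transfer $H_1(M_k)\to H_1(M_k')$ is annihilated by $d_k$, so it has order at most $d^{m_k}$. Hence $\liminf_k\tau(M_k')\ge1/(6\pi d)$.
\end{proof}

\appendix

\section{An inequality for Fuglede--Kadison determinants}\label{l2}

Let $\Delta$ be a group and let $f$ be a morphism of finitely generated Hilbert $\Delta$-modules. Its Fuglede--Kadison determinant is defined by
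\[
\log{\det}_\Delta(f)=\frac12\int_{(0,\infty)}\log x\,d\nu(x),
\]
where $\nu$ is the spectral measure of $f^*f$ with respect to the von Neumann trace. We use the following facts, all of which can be found in \cite{Lu02}.
\begin{enumerate}
\item[(a)] The determinant is unchanged under induction along an injective homomorphism (Theorem 3.14).
\item[(b)] If $\Delta$ is residually finite and $f$ is given by a matrix over $\mb{Z}\Delta$, then $\det_\Delta(f)\ge1$ (Theorem 13.3).
\item[(c)] For a weakly acyclic finite complex $D$ of Hilbert modules with non-zero determinants, put $\rho(D)=-\sum_j(-1)^j\log\det_\Delta(\partial_j)$. Let $0\to D'\to D\to D''\to0$ be a sequence of complexes which in each degree is an orthogonal direct sum decomposition. If $D'$ and $D$ are weakly acyclic with non-zero determinants, then so is $D''$, and $\rho(D)=\rho(D')+\rho(D'')$ (Theorem 3.35).
\item[(d)] Let $L$ be a finite CW-complex which is homotopy equivalent to a closed orientable hyperbolic 3-manifold $N$. Then the cellular $\ell^2$-chain complex of $\tilde L$ is weakly acyclic, and its $L^2$-torsion $\rho$ equals $-\vol(N)/6\pi$ (Theorem 4.3, with Theorem 3.96 and Lemma 13.6 for the homotopy invariance).
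\end{enumerate}

\begin{pro}\label{l2bound}
Let $L$ be a finite 3-dimensional CW-complex which is homotopy equivalent to a closed orientable hyperbolic 3-manifold $N$, and put $\Delta=\pi_1(N)$. Suppose that the 2-cells of $L$ are divided into two sets $I'$ and $I''$ such that:
\begin{itemize}
\item The restriction $A'$ of the boundary operator of $\tilde L$ to the lifts of the cells in $I'$ has a left inverse over $\mb{Z}\Delta$.
\item Every cell in $I''$ is attached along an edge path of length at most four.
\end{itemize}
Then $\log\det_\Delta(A')\ge\vol(N)/6\pi-8|I''|$.
\end{pro}

\begin{proof}
Let $(C_*,\partial_*)$ be the $\ell^2$-chain complex of $\tilde L$, and write $C_2=C_2'\oplus C_2''$ according to the two sets of cells. Let $U\subset C_1$ be the closure of the image of $\partial_2$. The operator $A'$ is an isomorphism of $C_2'$ onto a closed submodule $U'\subset U$. Let $U''$ be the orthogonal complement of $U'$ in $U$. Consider the complexes
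\begin{align*}
D'&=(0\to C_2'\to U'),\\
D&=(C_3\to C_2\to U),\\
D''=D/D'&=(C_3\to C_2''\to U''),
\end{align*}
in degrees three, two and one. The first two are weakly acyclic with non-zero determinants, by (b) and (d). Denote the maps in $D''$ by $E:C_3\to C_2''$ and $B:C_2''\to U''$. By (c), and dropping the subscript $\Delta$,
\[
\log\det\partial_2-\log\det\partial_3=\log\det A'+\log\det B-\log\det E.
\]
By (d), the left hand side equals $\vol(N)/6\pi+\log\det\partial_1$. The maps $\partial_1$ and $E$ are given by matrices over $\mb{Z}\Delta$, so (b) yields
\[
\frac{\vol(N)}{6\pi}\le\log\det A'+\log\det B.
\]
Finally, $B$ is the restriction of $\partial_2$ to $C_2''$ followed by an orthogonal projection, and the boundary of a lift of a cell in $I''$ has norm at most four. Since $\log x\le x$, we obtain
\[
\log\det B\le\tfrac12{\rm tr}(B^*B)\le 8|I''|. \qedhere
\]
\end{proof}

\end{document}
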